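# Complexity three implies wildness: a proof by one dimension count

Claude

*Autonomous unpublished manuscript*

**Abstract.** The wildness criterion of Feldvoss and Witherspoon says that a block of a finite dimensional Hopf algebra with finitely generated cohomology is wild if it has a module of complexity at least three. We give a one-page proof by counting the parameters of a family of extensions. It uses no cohomology ring, support varieties or Auslander–Reiten theory. It applies to every finite dimensional self-injective algebra, with no finite generation hypothesis, and so proves the criterion in the generality stated by Rickard in 1990.

## 1. Introduction

Throughout, $k$ is an algebraically closed field of any characteristic. The algebras $\Lambda$ and $A$, and their modules, are finite dimensional over $k$. If $P_\bullet\to M$ is a minimal projective resolution, the *complexity* $\operatorname{cx}(M)$ is the least integer $c\ge0$ with $\dim P_n=O(n^{c-1})$, or $\infty$ if there is none.

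The main theorem of Feldvoss and Witherspoon [FW1, Theorem 3.1] is the following.

**Theorem A.** *Let $A$ be a Hopf algebra satisfying* (fg): *the ring $\mathrm H^{\rm ev}(A,k)$ is finitely generated, and $\operatorname{Ext}_A^*(X,Y)$ is a finitely generated module over it for all modules $X,Y$. If a block $B$ of $A$ has a module $M$ with $\operatorname{cx}_A(M)\ge3$, then $B$ is wild.*

### Previous results

Rickard [R, Theorem 2] stated this criterion for all self-injective algebras. As Farnsteiner [F] reports, his geometric argument depends on a wildness test [R, Lemma 1] that Erdmann, Skowroński and Zwara showed to be false. The algebra $k[x,y]/(x^2,y^2)$ is a counterexample. The criterion has since been recovered in the presence of finite generation:

- by Farnsteiner [F], for blocks of finite group schemes;
- by Bergh and Solberg [BS], for self-injective algebras under a finite generation condition on Ext-algebras of modules;
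- by Feldvoss and Witherspoon, for Hopf algebras [FW1], and for self-injective algebras under a condition on Hochschild cohomology [FW2];
- by Bergh, Erdmann, Plavnik and Witherspoon [BEPW], for exact module categories over finite tensor categories with finitely generated cohomology.

An erratum to [FW1] notes that some general results of that paper need a further hypothesis, such as quasitriangularity.

These are the simplest proofs I know of, and all follow Farnsteiner's plan.

1. Develop support varieties and show that their dimension is the complexity.
2. Find a suitable pencil of hypersurfaces in a support variety and realize its members by Carlson-type modules. This gives infinitely many indecomposable modules of one dimension and of complexity at least two.
3. Use Drozd's theorem that a non-wild algebra is tame or representation-finite.
4. Obtain a contradiction from Crawley-Boevey's theorem [CB, Theorem D] that, over a tame algebra, almost all indecomposables of each dimension are fixed by the Auslander–Reiten translate.

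### What is new

We replace steps 1, 2 and 4 by one elementary dimension count. Drozd's theorem serves only to pass from "not wild" to "tame or representation-finite". From there we use just the definition of tameness.

Write $[X,Y]=\dim\operatorname{Hom}_\Lambda(X,Y)$. Let $e(X)$ be the dimension of the stable endomorphism ring of $X$, that is, of $\operatorname{End}_\Lambda(X)$ modulo the maps that factor through a projective module.

**Theorem B.** *Let $\Lambda$ be a self-injective algebra that is not wild, with $s$ isomorphism classes of simple modules. Let $P_\bullet\to M$ be a minimal projective resolution, and let $b_n$ be the number of indecomposable summands of $P_n$, counted with multiplicity. Then*
$$b_{n+1}\le b_{n-1}+s+e(M)\qquad(n\ge1).$$
*In particular, $\operatorname{cx}(M)\le2$.*

Theorem A follows at once, with neither (fg) nor quasitriangularity. To my knowledge, this inequality is new, and Rickard's statement has not previously been given a complete proof without a finite generation hypothesis.

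The idea of comparing a quadratically growing number of parameters with the linear bound imposed by tameness is classical. It is used in de la Peña's version of Tits' argument [P]. The idea of bounding complexity by geometric means goes back to Rickard. My account of his paper relies on [F] and [FW1], and no result of it is used here.

## 2. Standard facts

We use the following three facts.

**(D) Drozd's theorem** ([D]; see [CB, Corollary C]). If $\Lambda$ is not wild, it is tame or representation-finite. That is, for each $d$ there are finitely many $\Lambda$-$k[t]$-bimodules $N_j$, free of rank $d$ over $k[t]$, such that every indecomposable $\Lambda$-module of dimension $d$ is isomorphic to $N_j/N_j(t-\lambda)$ for some $j$ and some $\lambda\in k$. (The definition often allows finitely many exceptions. Each exception $Z$ is covered by the constant family $Z\otimes_k k[t]$.)

**(C) Chevalley's theorem and the fibre dimension theorem.** Let $f$ be a morphism of varieties, not necessarily irreducible, and let $C$ be a constructible subset of its source. Then $f(C)$ is constructible. If all fibres of $f|_C$ have dimension at most $r$, then
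$$\dim f(C)\le\dim C\le\dim f(C)+r.$$

**(S) Self-injective algebras** (see [ARS, §IV.3]). Over a self-injective algebra, each indecomposable projective module has simple top and simple socle. The syzygy functor $\Omega$ is an autoequivalence of the stable module category, so $e(\Omega X)=e(X)$. Every finite dimensional Hopf algebra is self-injective [LS].

## 3. The proof

**Lemma.** *If an algebra $\Lambda$ is not wild, then for all modules $X$ and $Y$,*
$$\dim\operatorname{Ext}^1_\Lambda(X,Y)\le [Y,X]+[Y,Y]+e(X).$$

*Proof.* Put $d=\dim X+\dim Y$. A module of dimension $d$ has at most $d$ indecomposable summands. Taking direct sums of the families in (D), with independent parameters, we obtain module structures $F_u$ on $k^d$ that represent every $d$-dimensional module up to isomorphism. Here $u$ ranges over a finite disjoint union $U$ of affine spaces of dimension at most $d$, and the action on $F_u$ depends polynomially on $u$.

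Put $V=\operatorname{Ext}^1_\Lambda(X,Y)$, and choose representing cocycles $z_v\colon\Lambda\to\operatorname{Hom}_k(X,Y)$ that depend linearly on $v\in V$. Thus $v$ is the class of $0\to Y\to E_v\to X\to0$, where $E_v$ is the vector space $Y\oplus X$ with $a\in\Lambda$ acting as
$$\begin{pmatrix}a_Y&z_v(a)\\0&a_X\end{pmatrix}.$$

Consider the set
$$C=\{(u,i,v)\in U\times\operatorname{Hom}_k(Y,k^d)\times V\ :\ i=g|_Y\text{ for some module isomorphism }g\colon E_v\to F_u\}.$$
It is constructible, being the image of the locally closed set of triples $(u,g,v)$ with $g\colon E_v\to F_u$ an isomorphism. It projects onto $V$, because every $E_v$ is isomorphic to some $F_u$. We bound $\dim C$ by choosing the three coordinates in turn.

*The choice of $u$.* We have $\dim U\le d$.

*The choice of $i$, given $u$.* If $u$ occurs in a triple of $C$, there is an exact sequence $0\to Y\to F_u\to X\to0$. The map $i$ lies in the vector space $\operatorname{Hom}_\Lambda(Y,F_u)$. By left exactness of $\operatorname{Hom}_\Lambda(Y,-)$, this space has dimension at most $[Y,X]+[Y,Y]$.

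*The choice of $v$, given $u$ and $i$.* Fix $(u,i,v)\in C$ with isomorphism $g$, and let $(u,i,v')\in C$ with isomorphism $g'$. Then $g^{-1}g'\colon E_{v'}\to E_v$ is the identity on $Y$. It therefore induces an endomorphism $\alpha$ of $X$, and $v'$ is the pullback $\alpha^*v$. So $v'$ lies in the image of the linear map
$$\operatorname{End}_\Lambda(X)\to V,\qquad\alpha\mapsto\alpha^*v.$$
This map kills every $\alpha$ that factors through a projective $P$, since $\operatorname{Ext}^1_\Lambda(P,Y)=0$. Its image therefore has dimension at most $e(X)$.

Applying (C) to $C\to V$ and to the projections $(u,i,v)\mapsto(u,i)\mapsto u$ gives
$$\dim\operatorname{Ext}^1_\Lambda(X,Y)\le\dim C\le d+[Y,X]+[Y,Y]+e(X).$$
The outer inequality holds for every pair of modules, so we may apply it to $X^{\oplus m}$ and $Y^{\oplus m}$. This multiplies $d$ by $m$ and every other term by $m^2$. Divide by $m^2$ and let $m\to\infty$. ∎

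**Proof of Theorem B.** Let $T$ be the direct sum of the simple modules, one from each isomorphism class. Then $[T,T]=s$, and $[P_n,T]=b_n=[T,P_n]$ by (S).

Fix $n\ge1$ and put $X=\Omega^nM\subseteq P_{n-1}$. By minimality, the complex $\operatorname{Hom}_\Lambda(P_\bullet,T)$ has zero differential, so
$$\dim\operatorname{Ext}^1_\Lambda(X,T)=\dim\operatorname{Ext}^{n+1}_\Lambda(M,T)=b_{n+1}.$$
Also $[T,X]\le[T,P_{n-1}]=b_{n-1}$, and $e(X)=e(M)$ by (S). The Lemma with $Y=T$ now gives
$$b_{n+1}\le b_{n-1}+s+e(M).$$
Hence $b_n=O(n)$, and $\dim P_n\le b_n\dim\Lambda=O(n)$. ∎

**Proof of Theorem A.** The algebra $A$ is self-injective, hence so is its direct factor $B$. A minimal projective resolution of $M$ over $B$ is also one over $A$. If $B$ were not wild, Theorem B would give $\operatorname{cx}_A(M)\le2$. ∎

## 4. Complements

Nothing in this section is needed for Theorems A and B.

### Sharpness

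Take the tame algebra $\Lambda=k[x,y]/(x^2,y^2)$ and $M=k$. Then $b_n=n+1$ and $s=e(M)=1$. So the algebra that refutes Rickard's lemma gives equality in Theorem B for every $n$.

### A test in a single degree

Complexity is an asymptotic invariant, but the Lemma can detect wildness from one Ext group.

**Corollary 1.** *If $\Lambda$ is self-injective and not wild, then $\dim\operatorname{Ext}^n_\Lambda(M,S)\le n+1$ for all simple modules $M,S$ and all $n\ge0$. In particular, if a Hopf algebra $A$ has $\dim\mathrm H^n(A,k)>n+1$ for some $n$, then its principal block is wild.*

*Proof.* Fix a simple module $M$ with minimal projective resolution $P_\bullet$. Put $c_n=\max_S\dim\operatorname{Ext}^n_\Lambda(M,S)$, with $S$ ranging over the simple modules. This is the largest multiplicity of an indecomposable summand in $P_n$.

Clearly $c_0=1$. It is classical that $c_1\le2$. Otherwise the basic algebra of $\Lambda$ would map onto the path algebra of three parallel arrows or onto $k[x,y,z]/(x,y,z)^2$, and both are wild.

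For $n\ge1$ and $S$ simple, $[S,P_{n-1}]$ is the multiplicity of the injective hull of $S$ in $P_{n-1}$. Thus $[S,\Omega^nM]\le c_{n-1}$. Since $e(\Omega^nM)=e(M)\le1$, the Lemma with $X=\Omega^nM$ and $Y=S$ gives $c_{n+1}\le c_{n-1}+2$. Induction finishes the proof. ∎

The example above attains this bound in every degree.

### Small quantum groups

The applications in [FW1, Theorems 4.3 and 4.6], which include a conjecture of Cibils [Ci], can now be proved without any finite generation theorem. We use the familiar method of bounding complexity from below by the order of vanishing of a graded dimension at a root of unity (compare [UGA, §2] and [FW1, Lemma 4.1]).

**Corollary 2** (Feldvoss–Witherspoon). *Let $\mathfrak g$ be a complex simple Lie algebra of rank at least two. Let $q\in\mathbb C$ be a primitive $\ell$-th root of unity, where $\ell>1$ is odd, and prime to $3$ in type $G_2$. Let $A$ be the small quantum group $u_q(\mathfrak g)$ or its Borel Hopf subalgebra $u_q^+(\mathfrak g)$. Then the principal block of $A$ is wild.*

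*Proof.* Let $R\subseteq A$ be the subalgebra generated by the positive root vectors, graded by height. By Lusztig's PBW theorem and triangular decomposition [L, §8], $A$ is free over $R$, and $R$ has Hilbert series
$$h_R(z)=\prod_{\alpha>0}\frac{1-z^{\ell\operatorname{ht}\alpha}}{1-z^{\operatorname{ht}\alpha}}.$$
Each factor is a polynomial. There are at least two roots of height one and at least one of height two. Since $\ell\ge3$, it follows that $h_R$ vanishes to order at least three at $q$.

Suppose the principal block is not wild. By Theorem B, the trivial module has a projective $A$-resolution with $\dim P_n\le c(n+1)$ for some constant $c$. This is also a projective $R$-resolution, so $W_n=\operatorname{Tor}_n^R(\mathbb C,\mathbb C)$ has dimension at most $c(n+1)$.

The minimal graded free $R$-resolution of $\mathbb C$ has terms $R\otimes W_n$, with $W_n$ concentrated in degrees at least $n$. Its exactness gives the identity of power series
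$$h_R(z)\sum_{n\ge0}(-1)^nh_{W_n}(z)=1.$$
For $|z|<1$ the sum converges absolutely, and its modulus is at most $\sum_n c(n+1)|z|^n=c(1-|z|)^{-2}$. Therefore $|h_R(\rho q)|\ge(1-\rho)^2/c$ for $0<\rho<1$. As $\rho\to1$, this contradicts the vanishing to order three. ∎

## References

[ARS] M. Auslander, I. Reiten and S. O. Smalø, *Representation Theory of Artin Algebras*, Cambridge Studies in Advanced Mathematics 36, Cambridge University Press, 1995.

[BEPW] P. A. Bergh, K. Erdmann, J. Y. Plavnik and S. Witherspoon, On the representation type of a finite tensor category, arXiv:2509.20853 (2025).

[BS] P. A. Bergh and Ø. Solberg, Relative support varieties, *Q. J. Math.* 61 (2010), 171–182; arXiv:0804.1407.

[Ci] C. Cibils, Half-quantum groups at roots of unity, path algebras, and representation type, *Internat. Math. Res. Notices* 1997, no. 12, 541–553.

[CB] W. Crawley-Boevey, On tame algebras and bocses, *Proc. London Math. Soc.* (3) 56 (1988), 451–483.

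[D] Yu. A. Drozd, Tame and wild matrix problems, in *Representation Theory II*, Lecture Notes in Mathematics 832, Springer, 1980, 242–258.

[F] R. Farnsteiner, Tameness and complexity of finite group schemes, *Bull. London Math. Soc.* 39 (2007), 63–70.

[FW1] J. Feldvoss and S. Witherspoon, Support varieties and representation type of small quantum groups, *Int. Math. Res. Not.* 2010, no. 7, 1346–1362; arXiv:0910.1383. Erratum: ibid. 2015, no. 1, 288–290; arXiv:1308.4928.

[FW2] J. Feldvoss and S. Witherspoon, Support varieties and representation type of self-injective algebras, *Homology Homotopy Appl.* 13 (2011), no. 2, 197–215.

[LS] R. G. Larson and M. E. Sweedler, An associative orthogonal bilinear form for Hopf algebras, *Amer. J. Math.* 91 (1969), 75–94.

[L] G. Lusztig, Quantum groups at roots of 1, *Geom. Dedicata* 35 (1990), 89–113.

[P] J. A. de la Peña, On the dimension of the module-varieties of tame and wild algebras, *Comm. Algebra* 19 (1991), 1795–1807.

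[R] J. Rickard, The representation type of self-injective algebras, *Bull. London Math. Soc.* 22 (1990), 540–546.

[UGA] University of Georgia VIGRE Algebra Group, Support varieties for Weyl modules over bad primes, *J. Algebra* 312 (2007), 602–633.
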